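\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\setlist[enumerate]{leftmargin=*, label=(\roman*)}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

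\begin{document}

\title[Fluctuations of the KPZ equation in every dimension]
{A power saving for the fluctuations of \\ the KPZ equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the KPZ equation on $\R^d$ with a Gaussian noise that is white in time, and smooth with
finite range in space. We prove that the height deviates from its linear growth by at most
$Ct^{1/2-\eps}$ in an exponential Orlicz norm, where $\eps>0$ depends only on $d$. Hence the
fluctuation exponent is strictly less than $1/2$ and the wandering exponent is strictly less than
$3/4$. The result holds in every dimension, for every noise strength and for every constant, possibly
degenerate, diffusion matrix. By dominating the convex solution operators with certainty equivalents,
we reduce the equation to a random max-plus semigroup. For the latter, we show that the Efron--Stein
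inequality loses a fixed factor on many scales.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the size of the fluctuations in the Kardar--Parisi--Zhang (KPZ)
equation~\cite{KPZ}
\begin{equation} \label{eq:KPZ}
 \begin{cases}
  \partial_t h=\frac12\tr(aD^2h)+\frac12|\nabla h|^2+\varphi*\xi & \text{in } (0,\infty)\times\R^d,\\
  h(0,\cdot)=0 & \text{in } \R^d,
 \end{cases}
\end{equation}
where $d\geq1$, the matrix $a$ is symmetric and positive semidefinite, $\xi$ is a space-time white
noise, and the convolution with $\varphi\in C_c^\infty(\R^d)$ is taken in space. After a linear change
of variables, this covers every Hamilton--Jacobi equation with such a forcing, a constant nonnegative
viscosity and a positive definite quadratic form as Hamiltonian. The solution grows linearly in time.
Its fluctuations are expected to be of order $t^\chi$, with $\chi=1/3$ for $d=1$ and $\chi<1/3$ for
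$d\geq2$. The Gaussian Poincar\'e inequality gives $\Var h(t,x)\leq Ct$, that is, $\chi\leq1/2$.
Proving the strict inequality $\chi<1/2$ is a long-standing problem for growth models that are not
exactly solvable, see~\cite{Cha14}. We solve it for equation~\eqref{eq:KPZ}.
Theorem~\ref{thm:main} provides $\eps=\eps(d)>0$ and constants $\gamma,C$ such that
\begin{equation} \label{eq:result}
 \E\left[\exp\left(\frac{|h(t,x)-\gamma t|}{Ct^{1/2-\eps}}\right)\right]\leq2
 \quad\text{for all } t\geq1 \text{ and } x\in\R^d.
\end{equation}
In particular, $\Var h(t,x)=O(t^{1-2\eps})$. The associated directed polymer wanders by at most
$O(t^{3/4-\eps/2})$, see Corollary~\ref{cor:wander}.

The proof has two parts. The first part builds on an idea of Blessing and Kupper~\cite{BK}. They
dominate a convex Hamilton--Jacobi semigroup by a certainty equivalent $\phi^{-1}(\E[\phi(\cdot)])$,
and use convexity to turn this bound into a continuity estimate in an exponential Orlicz norm. The
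solution operators $S$ of equation~\eqref{eq:KPZ} are convex as well. The Hopf--Cole transform
linearizes them only if $a$ is a positive multiple of the identity, but they always satisfy
\begin{equation} \label{eq:dom intro}
 S\Big(\nu\log\sum_ie^{f_i/\nu}\Big)\leq\nu\log\sum_ie^{Sf_i/\nu}
\end{equation}
for a suitable $\nu>0$, see Lemma~\ref{lem:dom}. If the $f_i$ are narrow parabolas, this dominates $S$
by an entropic certainty equivalent with a random kernel. It follows that $S$ is max-plus linear up to
logarithmic errors. Combined with convexity, the same inequality shows that the kernel hardly depends
on the noise outside a thin tube. We are thus led to a max-plus semigroup in discrete time with bounded
weights of finite range, see Theorem~\ref{thm:red}.

In the second part, we study such semigroups without any assumption of Gaussianity. Let $s(n)$ be the
largest variance that $n$ time steps can produce under a class of boundary conditions. By the
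Efron--Stein inequality, $s(n)/n$ does not increase along powers of two. Suppose that it is almost
constant over a range of scales. Then the contribution of a block of time steps is almost a sum of
independent terms, so it has a Gaussian lower tail. By shear invariance, this contribution is also
almost unchanged when the weights in the block are translated. It therefore dominates the maximum of
many independent competitors, and its lower tail is thinner than Gaussian. This contradiction shows
that $s(n)/n$ drops by a fixed factor, see Lemma~\ref{lem:step}. Repeating the argument gains a large
power of a logarithm, and a renormalization in the Orlicz norm converts this gain into a power of $n$,
see Theorem~\ref{thm:power}.

We now compare the result with earlier work. For $d=1$ and space-time white noise, the exponent $1/3$
was established by Bal\'azs, Quastel and Sepp\"al\"ainen~\cite{BQS}. Their proof relies on an explicit
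invariant measure, which is not available for smooth noise. For $d\geq3$, weak noise and $a$ a positive
multiple of the identity, the fluctuations stay bounded~\cite{MSZ,MU,DGRZ}. Outside of solvable or
perturbative situations, the standard tool is hypercontractivity, which improves the linear variance
bound by a factor $\log t$. It was introduced to first passage percolation by Benjamini, Kalai and
Schramm~\cite{BKS}, and it has been applied to directed last passage percolation~\cite{Gra}, directed
polymers~\cite{AZ,Cha14}, random Hamilton--Jacobi equations~\cite{MN} and discrete growth
models~\cite{Cha23}. The corresponding bound $3/4$ for the wandering exponent goes back to Newman and
Piza~\cite{NP}, see also~\cite{Mej}. The closest work is that of Basu, Sidoravicius and
Sly~\cite{BSS1,BSS2}, who obtain a power saving for rotationally invariant Riemannian first passage
percolation in the plane, the analogue of $d=1$. The plan of exploiting a continuous symmetry and
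collecting a gain on many scales is theirs. Their gain comes from disorder chaos, whereas ours comes
from the comparison of lower tails. To our knowledge, no power saving was known for
equation~\eqref{eq:KPZ} outside the weak disorder regime, in any dimension. Two further ideas are
borrowed. Shear invariance is a standard tool for the randomly forced Burgers
equation~\cite{BCK,BaKh}, and the fact that disjoint channels make one tail thin appears in Kesten's
work on large deviations~\cite{Kes}. Our $\eps$ is extremely small, and the method does not apply to
lattice models or to non-quadratic Hamiltonians.

Section~\ref{sec:prelim} recalls the probabilistic tools. Section~\ref{sec:maxplus} contains the
abstract result on max-plus semigroups, and Section~\ref{sec:KPZ} applies it to
equation~\eqref{eq:KPZ}.

\section{Preliminaries on Orlicz norms and concentration}
\label{sec:prelim}

We use the Young function $\Phi(x):=e^{|x|}-1$. The Luxemburg norm of a random variable $Z$ is
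\[ \|Z\|_\Phi:=\inf\big\{m>0\colon\E\big[e^{|Z|/m}\big]\leq2\big\}, \]
and $\|Z\|_p$ denotes its $L^p$-norm.

\begin{lemma} \label{lem:orlicz}
 Let $Z,Z_1,\dots,Z_N$ be random variables with finite Luxemburg norm.
 \begin{enumerate}
  \item $\E|Z|\leq\|Z\|_\Phi$, $\|\E Z\|_\Phi\leq\|Z\|_\Phi$ and
   $\P(|Z|>u\|Z\|_\Phi)\leq2e^{-u}$ for all $u\geq0$.
  \item If $\E[e^{|Z|/m}]\leq R$ for some $R\geq2$, then $\|Z\|_\Phi\leq m\log_2R$.
  \item $\|\max_i|Z_i|\|_\Phi\leq\log_2(2N)\max_i\|Z_i\|_\Phi$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Part~(i) follows from the inequalities of Jensen and Markov. For~(ii), apply Jensen's inequality to
 the concave function $x\mapsto x^{1/\log_2R}$. Part~(iii) is~(ii) with $R=2N$.
\end{proof}

The next two lemmas are classical. For the first one, see~\cite{ES}, \cite[Section~6.1]{BLM}
and~\cite[Chapter~V]{Pet}.

\begin{lemma} \label{lem:indep}
 Let $Z$ be a square integrable function of independent random elements $\omega_1,\dots,\omega_n$, and
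 let $\Var_j$ be the variance in $\omega_j$ with the other elements fixed.
 \begin{enumerate}
  \item There is an orthogonal decomposition $Z-\E Z=\sum_SZ_S$, indexed by the nonempty subsets of
   $\{1,\dots,n\}$, such that $\E[Z\,|\,\omega_j,\,j\in J]-\E Z=\sum_{S\subset J}Z_S$ for all $J$. In
   particular, $\E[\Var_jZ]=\sum_{S\ni j}\|Z_S\|_2^2$, and the Efron--Stein inequality
   $\Var Z\leq\sum_j\E[\Var_jZ]$ holds.
  \item If changing a single $\omega_j$ changes $Z$ by at most $2$, then
   $\E[e^{\lambda(Z-\E Z)}]\leq e^{n\lambda^2/2}$ for all $\lambda\in\R$. Hence
   $\P(|Z-\E Z|>u\sqrt n)\leq2e^{-u^2/2}$ and $\|Z-\E Z\|_3\leq C\sqrt n$.
  \item If $Z=\sum_jY_j$ with independent centered $Y_j$, then the distribution function of
   $Z/\|Z\|_2$ differs from the standard normal one by at most $C\|Z\|_2^{-3}\sum_j\|Y_j\|_3^3$.
 \end{enumerate}
 Here $C$ is an absolute constant.
\end{lemma}

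For the second one, see~\cite[Chapters~4 and~5]{Bog}.

\begin{lemma} \label{lem:gauss}
 Let $\xi$ be a white noise on $\R\times\R^d$, and let $F$ be a measurable function with
 $|F(\xi+g)-F(\xi)|\leq\Lambda\|g\|_{L^2}$ for all $g\in L^2(\R\times\R^d)$.
 \begin{enumerate}
  \item $\E[e^{\lambda(F-\E F)}]\leq e^{\Lambda^2\lambda^2/2}$ for all $\lambda\in\R$.
  \item The Malliavin derivative $DF$ exists, and for every $g$ the derivative of $F$ in the direction
   $g$ is almost surely $\langle DF,g\rangle$. For every Borel set $O\subset\R\times\R^d$,
   \[ \big\|F-\E\big[F\,\big|\,\xi|_O\big]\big\|_2^2\leq\E\big[\|\one_{O^c}DF\|_{L^2}^2\big]. \]
 \end{enumerate}
\end{lemma}

\section{Shear-invariant max-plus semigroups}
\label{sec:maxplus}

In this section, $C$ denotes a constant that depends only on $d$ and may change from line to line. For
$E\subset\R$, we say that a pair $(x,y)\in\R^d\times\R^d$ \emph{lies over} $E$ if $E$ contains the
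closed interval between the first coordinates of $x$ and $y$.

\begin{assumption} \label{ass:medium}
 The weights $(\eta_j)_{j\in\N}$ are independent and identically distributed random continuous
 functions $\R^d\times\R^d\to[-1,1]$ with the following properties.
 \begin{enumerate}
  \item For all $p,q\in\R^d$, the function $\eta_1(\cdot+p,\cdot+q)$ has the same law as $\eta_1$.
  \item If $E_1,\dots,E_N\subset\R$ have mutual distances larger than $2$, then the restrictions of
   $\eta_1$ to the sets of pairs lying over $E_1,\dots,E_N$ are independent.
 \end{enumerate}
\end{assumption}

\begin{example}
 Let $\eta_j(x,y):=V_j(y)$, where the $V_j\colon\R^d\to[-1,1]$ are independent copies of a continuous
 stationary field with range of dependence $2$. The operators defined below then describe the inviscid
 Burgers equation with random kicks.
\end{example}

Let $I=[s,t]$ be an interval with integer endpoints $0\leq s<t$ and length $|I|=t-s$. The weights in
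$I$ are $\eta_{s+1},\dots,\eta_t$. A path on $I$ is a sequence $z=(z_s,\dots,z_t)$ in $\R^d$. We set
\[ A_I(z):=\sum_{j=s+1}^t\Big(\eta_j(z_{j-1},z_j)-\tfrac12|z_j-z_{j-1}|^2\Big),\qquad
   \cL_I(x,y):=\max_{z_s=x,\,z_t=y}A_I(z), \]
and call the maximizers geodesics. The operators $f\mapsto\sup_y(\cL_I(\cdot,y)+f(y))$ form a random
max-plus semigroup.

The chord of a path $z$ is the affine path $\bar z$ with the same endpoints. Let $\cK(z)$ be half the
sum of the squared increments of $z-\bar z$. Then
\begin{equation} \label{eq:reduced}
 A_I(z)+\frac{|z_t-z_s|^2}{2|I|}=\sum_{j=s+1}^t\eta_j(z_{j-1},z_j)-\cK(z),\qquad
 \max_j|z_j-\bar z_j|^2\leq2|I|\cK(z).
\end{equation}
By comparison with its chord, a geodesic satisfies $\cK(z)\leq2|I|$. It therefore stays within distance
$2|I|$ of the chord. We define $m_n:=\E[\cL_{[0,n]}(0,0)]$ and
\[ U_I(x,y):=\cL_I(x,y)+\frac{|x-y|^2}{2|I|}-m_{|I|},\qquad U_I^*(R):=\sup_{|x|,|y|\leq R}|U_I(x,y)|. \]
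For a deterministic path $v$, the shear $\Theta^v$ replaces each weight $\eta_j$ by
$\eta_j(\cdot+v_{j-1},\cdot+v_j)$. It preserves the law of the weights.

\begin{lemma} \label{lem:basic}
 For every interval $I$, the following statements hold.
 \begin{enumerate}
  \item $U_I$ is a continuous, stationary and centered field on $\R^{2d}$ with $|U_I|\leq2|I|$.
  \item For $R\geq\max\{2,|I|\}$, there is a deterministic set of at most $R^C$ points such that
   $U_I^*(R)$ exceeds the maximum of $|U_I|$ over this set by at most $10$. In particular,
   \[ \|U_I^*(R)\|_\Phi\leq C\big(1+\|U_I(0,0)\|_\Phi\big)\log R. \]
  \item Let $|I|$ be even, and let $I_1,I_2$ be the two halves of $I$. If a geodesic from $x$ to $y$ is
   at $p$ at the middle time and $q:=(x+y)/2$, then
   \[ \frac{2|p-q|^2}{|I|}\leq U_{I_1}(x,p)+U_{I_2}(p,y)-U_{I_1}(x,q)-U_{I_2}(q,y). \]
 \end{enumerate}
\end{lemma}
\begin{proof}
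 First, by equation~\eqref{eq:reduced}, the quantity $U_I(x,y)+m_{|I|}$ lies in $[-|I|,|I|]$. It is the
 maximum of a jointly continuous function over a fixed compact set of deviations $z-\bar z$, so it is
 continuous in $(x,y)$. Adding an affine path $v$ to $z$ does not change $\cK(z)$. Hence a translation
 of $(x,y)$ has the same effect as a shear, and~(i) follows.

 Second, move both endpoints of a geodesic by at most $|I|^{-1/2}$ and keep its other points. The sum of
 the weights changes by at most $4$. The vector of increments of $z-\bar z$ has length at most
 $2|I|^{1/2}$ and changes by at most $2|I|^{-1/2}$, so $\cK$ increases by at most $6$. By symmetry,
 $U_I$ changes by at most $10$. A grid and Lemma~\ref{lem:orlicz}(iii) yield~(ii).

 Third, the inequality in~(iii) is a rearrangement of
 $\cL_{I_1}(x,p)+\cL_{I_2}(p,y)\geq\cL_{I_1}(x,q)+\cL_{I_2}(q,y)$.
\end{proof}

\subsection{A logarithmic gain}
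\label{sec:log}

Let $L$ be a power of two that is sufficiently large depending on $d$. We put
\[ \ell:=\log L,\qquad r(n):=\ell^4n^{3/4}, \]
and let $M$ be the power of two in $[\ell^{22},2\ell^{22})$. A dyadic interval is an interval of the
form $[i2^k,(i+1)2^k]$ with $i,k\in\N_0$. A path $z$ on a dyadic interval $I$ is \emph{admissible} if
$|z_t-z_s|\leq r(t-s)$ for every dyadic interval $[s,t]\subset I$. Summing a geometric series shows that
an admissible path stays within distance $3r(|I|)$ of its starting point. We assume that $3r(L)\leq L$.

\begin{definition} \label{def:class}
 Let $n\leq L$ be a power of two. The class $\cC(n)$ consists of the random variables
 \[ G=\sup\big\{\pi(z_0,z_n)+A_{[0,n]}(z)\colon z\text{ is an admissible path on }[0,n]\big\}, \]
 where $\pi\colon\R^{2d}\to[-\infty,\infty)$ is deterministic, bounded from above and not identically
 $-\infty$, and $\pi(x,y)=-\infty$ unless $|x|\leq L(L-n)$ and $|x-y|\leq r(n)$. We write $\tilde G$
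 for the same supremum over all paths, and we set
 \[ s(n):=\sup_{G\in\cC(n)}\Var G. \]
\end{definition}

Both $G$ and $\tilde G$ are continuous functions of the weights for locally uniform convergence. They
change by at most $2$ if one weight is changed, so Lemma~\ref{lem:indep}(ii) applies to them.

\begin{lemma} \label{lem:class}
 Let $n\leq L$ be a power of two and $G\in\cC(n)$.
 \begin{enumerate}
  \item Let $J\subsetneq[0,n]$ be a dyadic interval, and fix the weights outside $J$. As a function of
   the weights in $J$, the variable $G$ belongs to $\cC(|J|)$. Consequently, $s(n)/n\leq s(n')/n'\leq1$
   for all powers of two $n'\leq n$.
  \item $0\leq\tilde G-G\leq2n$ and $\P(\tilde G\neq G)\leq\exp(-\ell^8/4)$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 A dyadic interval that is not contained in $J$ has no endpoint in the interior of $J$. We may
 therefore first take the supremum over the part of the path outside $J$, with the two endpoints on $J$
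 held fixed. This produces a new function $\pi$. It satisfies the conditions of
 Definition~\ref{def:class}, because $L(L-n)+3r(n)\leq L(L-|J|)$. The second claim of~(i) follows from
 the Efron--Stein inequality for blocks of length $n'$ and from $s(1)\leq1$.

 If $|x-y|\leq r(n)$, then the chord from $x$ to $y$ is admissible. Hence $0\leq\tilde G-G\leq2n$. By
 Lemma~\ref{lem:basic}(ii) and Lemma~\ref{lem:indep}(ii), the event
 \[ U_I^*(2L^2)\leq\ell^4|I|^{1/2}\quad\text{for all dyadic } I\subset[0,L] \]
 fails with probability at most $L^C\exp(-(\ell^4-10)^2/2)\leq\exp(-\ell^8/4)$. Suppose that it holds,
 and let $z$ be a geodesic with $\pi(z_0,z_n)>-\infty$. It stays in the ball of radius $2L^2$, and its
 restrictions to subintervals are geodesics. If its displacement on a dyadic interval of length
 $k\geq2$ is at most $r(k)$, then Lemma~\ref{lem:basic}(iii) bounds its displacement on each half by
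 \[ \tfrac12r(k)+\sqrt2\,\ell^2k^{3/4}\leq r(k/2). \]
 By induction, $z$ is admissible. Thus $\tilde G=G$.
\end{proof}

The following lemma is the core of the paper.

\begin{lemma} \label{lem:step}
 There is an absolute constant $c_0\in(0,1)$ such that, for all sufficiently large $L$ and all powers
 of two $n$ with $M^2n\leq L$,
 \[ \frac{s(M^2n)}{M^2n}\leq\max\left\{(1-c_0)\frac{s(n)}{n},\,\ell^{-6}\right\}. \]
\end{lemma}
\begin{proof}
 Let $p_N$ be the probability that a standard normal variable is at most $-8\sqrt N$. It decays only
 exponentially in $N$, so we can fix $N\in\N$ with $p_N\geq4N^{-N}$. Set $c_0:=p_N/100$. If the claim
 fails, there is $G\in\cC(M^2n)$ with
 \[ \Var G>(1-c_0)M^2s(n)\quad\text{and}\quad\Var G>\ell^{-6}M^2n. \]
 Put $\sigma^2:=Ms(n)$. Lemma~\ref{lem:class}(i) gives
 \begin{equation} \label{eq:sigma}
  s(Mn)\leq\sigma^2\quad\text{and}\quad\ell^{-6}Mn\leq\sigma^2.
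 \end{equation}

 First, we find a block whose contribution to $G$ is almost Gaussian. Divide $[0,M^2n]$ into $M^2$
 short blocks of length $n$, and let $G-\E G=\sum_SG_S$ be the decomposition of
 Lemma~\ref{lem:indep}(i) with respect to these blocks. With $v_S:=\|G_S\|_2^2$, we have
 \[ \sum_{S\ni j}v_S\leq s(n)\quad\text{for all } j,\qquad\sum_Sv_S\geq(1-c_0)M^2s(n). \]
 Hence $\sum_S(|S|-1)v_S\leq c_0M^2s(n)$, and therefore
 \[ \sum_j\big(s(n)-v_{\{j\}}\big)\leq2c_0M^2s(n). \]
 All terms on the left are nonnegative. The middle half of $[0,M^2n]$ consists of $M/2$ dyadic
 intervals of length $Mn$. For one of them, say $J$, we have
 $\sum_{j\in J}v_{\{j\}}\geq(1-4c_0)\sigma^2$, where we identify $J$ with the set of its $M$ short
 blocks. Let $\E_J$ and $\P_J$ denote integration over the weights in $J$ only, and let
 $\mathcal F_J$ be the $\sigma$-algebra generated by these weights. Define
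 \[ Y:=\sum_{j\in J}G_{\{j\}},\qquad Z:=\E[G\,|\,\mathcal F_J]-\E G,\qquad D:=G-\E_JG. \]
 The variables $Z$ and $D$ are the sums of the $G_S$ over $S\subset J$ and over
 $S\cap J\neq\emptyset$, respectively. Since $\|D\|_2^2\leq\sigma^2$ and
 $\|Y\|_2^2\geq(1-4c_0)\sigma^2$, orthogonality gives
 \begin{equation} \label{eq:close}
  \|D-Z\|_2\leq2\sqrt{c_0}\,\sigma\quad\text{and}\quad\|Z-Y\|_2\leq2\sqrt{c_0}\,\sigma.
 \end{equation}
 The summands of $Y$ are independent, and $\|G_{\{j\}}\|_3\leq C\sqrt n$ by
 Lemma~\ref{lem:indep}(ii). As $\|Y\|_2\geq\sigma/2$, Lemma~\ref{lem:indep}(iii) and
 inequality~\eqref{eq:sigma} yield
 \begin{equation} \label{eq:thick}
  \P\big(Y\leq-4\sqrt N\sigma\big)\geq p_N-CMn^{3/2}\sigma^{-3}\geq p_N-C\ell^{-2}.
 \end{equation}

 Second, we show that this contribution is almost translation invariant. Let $\rho:=3r(Mn)$ and
 $|u|\leq4N\rho$. Let $\Theta_u$ replace every weight $\eta_j$ in $J$ by
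 $\eta_j(\cdot+ue_1,\cdot+ue_1)$ and keep the other weights. Let $v$ be the path on $[0,M^2n]$ that
 vanishes at both ends, equals $ue_1$ on the middle half and is affine on the two remaining quarters.
 The path $z\mp v$ collects the same weights after the shear $\Theta^{\pm v}$ as $z$ does before the
 shear. The parallelogram identity therefore gives
 \[ \tilde G\circ\Theta^v+\tilde G\circ\Theta^{-v}\geq2\tilde G-\theta,\quad\text{where}\quad
    \theta:=\sum_j|v_j-v_{j-1}|^2=\frac{8u^2}{M^2n}\leq\frac{C\ell^8(Mn)^{1/2}}{M}. \]
 On $J$ the shear $\Theta^{\pm v}$ acts as $\Theta_{\pm u}$, and outside $J$ it preserves the law of the
 weights. Conditioning on $\mathcal F_J$, we find that
 $\tilde Z:=\E[\tilde G\,|\,\mathcal F_J]-\E\tilde G$ satisfies
 \[ Q:=\tilde Z\circ\Theta_u+\tilde Z\circ\Theta_{-u}-2\tilde Z\geq-\theta. \]
 Since $\E Q=0$, it follows that $\E|Q|\leq2\theta$. Moreover, $\|\tilde Z\|_3\leq C(Mn)^{1/2}$ by
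 Lemma~\ref{lem:indep}(ii). As $\Theta_u$ preserves $\P$, we obtain
 \begin{align*}
  \|\tilde Z\circ\Theta_u-\tilde Z\|_2^2=-\E[\tilde ZQ]
  &\leq\big(\E|Q|\big)^{1/2}\big(\E[\tilde Z^2|Q|]\big)^{1/2}\\
  &\leq C\theta^{1/2}(Mn)^{3/4}\leq C\ell^4M^{-1/2}Mn\leq C\ell^{-1}\sigma^2.
 \end{align*}
 By Lemma~\ref{lem:class}(ii), we have $\|\tilde Z-Z\|_2\leq2L\exp(-\ell^8/8)$, whereas $\sigma\geq1$.
 Together with inequality~\eqref{eq:close}, this shows for large $L$ that
 \begin{equation} \label{eq:invariant}
  \|D\circ\Theta_u-Y\|_2\leq5\sqrt{c_0}\,\sigma\quad\text{for all } |u|\leq4N\rho.
 \end{equation}

 Third, we construct independent competitors. For $0\leq i<4N$, let
 \[ E_i:=[i\rho,(i+1)\rho)+4N\rho\,\Z. \]
 Define $G^i$ like $G$, but allow only those paths whose first coordinate at the initial time of $J$
 belongs to $E_i$. We discard the indices with $G^i=-\infty$. Then $G=\max_iG^i$. Fix the weights
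 outside $J$. As in Lemma~\ref{lem:class}(i), each $G^i$ belongs to $\cC(Mn)$, so its variance is at
 most $\sigma^2$. Hence
 \[ \E_JG\leq\max_i\E_JG^i+\Big(\sum_i\E_J\big[(G^i-\E_JG^i)^2\big]\Big)^{1/2}
    \leq\max_i\E_JG^i+2\sqrt N\sigma. \]
 For an index $i$ that attains the maximum, Chebyshev's inequality gives
 \[ \P_J\big(G^i\leq\E_JG-3\sqrt N\sigma\big)\leq1/N. \]
 An admissible path moves by at most $\rho$ during $J$. Thus $G^i\circ\Theta_{4k\rho}$ uses the weights
 in $J$ only at pairs lying over $E_i+[-\rho,\rho]+4k\rho$. For $0\leq k<N$, these sets have mutual
 distances at least $\rho>2$. By Assumption~\ref{ass:medium}, the variables $G^i\circ\Theta_{4k\rho}$
 are independent copies of $G^i$ under $\P_J$. Since $D\circ\Theta_u\geq G^i\circ\Theta_u-\E_JG$, we
 obtain
 \[ \P\big(D\circ\Theta_{4k\rho}\leq-3\sqrt N\sigma\text{ for all }0\leq k<N\big)\leq N^{-N}. \]

 Finally, inequality~\eqref{eq:invariant} and Chebyshev's inequality imply
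 \begin{align*}
  \P\big(Y\leq-4\sqrt N\sigma\big)
  &\leq N^{-N}+\sum_{k=0}^{N-1}\P\big(|D\circ\Theta_{4k\rho}-Y|>\sqrt N\sigma\big)\\
  &\leq N^{-N}+25c_0\leq p_N/2.
 \end{align*}
 For large $L$, this contradicts inequality~\eqref{eq:thick}.
\end{proof}

\begin{theorem} \label{thm:log}
 Under Assumption~\ref{ass:medium}, every power of two $L\geq L_0(d)$ satisfies
 \[ \|U_{[0,L]}(0,0)\|_\Phi\leq\frac{C\sqrt L}{(\log L)^3}. \]
\end{theorem}
\begin{proof}
 Let $k:=\lceil6c_0^{-1}\log\ell\rceil$ and $n:=M^{2k}$. Since $\log n\leq C(\log\ell)^2$, we have
 $n\leq L^{1/4}$ for large $L$. Starting from $s(1)\leq1$ and applying Lemma~\ref{lem:step} $k$ times,
 we get $s(n)\leq\ell^{-6}n$.

 Let $G\in\cC(L)$ be given by $\pi(0,0):=0$ and $\pi:=-\infty$ elsewhere, so that
 $\tilde G=\cL_{[0,L]}(0,0)$. Put $\lambda:=\ell^3/\sqrt L$, and reveal the weights in consecutive
 blocks of length $n$. The increments of the resulting Doob martingale of $G$ are bounded by
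 $2n\leq1/\lambda$. By Lemma~\ref{lem:class}(i) and Jensen's inequality, their conditional variances
 are at most $s(n)$. From $e^x\leq1+x+x^2$ for $|x|\leq1$, we obtain
 \[ \E\big[e^{\pm\lambda(G-\E G)}\big]\leq\exp\big(\lambda^2s(n)L/n\big)\leq e. \]
 Hence $\|G-\E G\|_\Phi\leq C/\lambda$ by Lemma~\ref{lem:orlicz}(ii).

 Let $\Delta:=\tilde G-G\geq0$. Lemma~\ref{lem:class}(ii) gives $\E\Delta\leq1$, and
 Lemma~\ref{lem:indep}(ii), applied to $\Delta/2$, gives
 $\E[e^{2\lambda\Delta}]\leq\exp(2\lambda+8\ell^6)$. By the Cauchy--Schwarz inequality,
 \[ \E\big[e^{\lambda\Delta}\big]\leq1+\P(\Delta\neq0)^{1/2}\,\E\big[e^{2\lambda\Delta}\big]^{1/2}
    \leq1+\exp\big(-\ell^8/8+\lambda+4\ell^6\big)\leq2. \]
 Thus $\|\tilde G-\E\tilde G\|_\Phi\leq C/\lambda$.
\end{proof}

\subsection{Renormalization}

Theorem~\ref{thm:log} is uniform over all weights that satisfy Assumption~\ref{ass:medium}. We may
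therefore apply it to truncated versions of the fields $U_I$ on any scale. The truncation costs only two
factors of $\log L$, so a net gain remains.

\begin{theorem} \label{thm:power}
 There are $\eps_0\in(0,1/4]$ and $C\geq0$, depending only on $d$, such that
 Assumption~\ref{ass:medium} implies
 \[ \|U_{[0,n]}(0,0)\|_\Phi\leq Cn^{1/2-\eps_0}\quad\text{for all powers of two } n. \]
\end{theorem}
\begin{proof}
 Let $L\geq16$ be a large power of two, to be fixed at the end. The constants in this proof do not
 depend on $L$. Define $\eps_0$ by $L^{\eps_0}=2$, and put
 \[ \sigma_n:=3Ln^{1/2-\eps_0},\qquad w_n:=(n\sigma_n)^{1/2}. \]
 We prove by induction over the powers of two that
 \begin{equation} \label{eq:hyp}
  \|U^*_{[0,n]}(w_n)\|_\Phi\leq\sigma_n.
 \end{equation}
 For $n<L$, this follows from $|U_{[0,n]}|\leq2n$. Suppose that it holds for all powers of two up to
 $n$. We prove it for $nL$. Write $\sigma:=\sigma_n$, $w:=w_n$ and $I_j:=[(j-1)n,jn]$.

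 First, we turn the induction hypothesis into a global bound. Let $C_0:=2d+2$ and
 \[ \Xi_j:=\sup\left(\frac{|U_I(x,y)|}{\sigma}
    -C_0\log\Big(2^k\Big(L+\frac{|x|+|y|}{w}\Big)\Big)\right)^+, \]
 where the supremum is taken over $x,y\in\R^d$, $k\geq0$ and the dyadic intervals $I\subset I_j$ of
 length $2^{-k}n$. For such an interval, $\sigma_{|I|}\leq\sigma$ and $w_{|I|}\geq2^{-k}w$. We cover
 $\R^{2d}$ by cubes of side length $2^{-k}w/\sqrt d$. By stationarity and inequality~\eqref{eq:hyp}, the
 supremum of $e^{|U_I|/\sigma}$ over each cube has expectation at most $2$. Summing over the cubes, the
 intervals and $k$ gives
 \[ \E\big[e^{\Xi_j}\big]\leq1+C\sum_{k\geq0}2^{k(1+2d-C_0)}L^{2d-C_0}\leq1+CL^{-2}. \]
 The $\Xi_j$ are independent. Hence $\Xi:=\Xi_1+\dots+\Xi_L$ satisfies $\|\Xi\|_\Phi\leq1$ for large
 $L$.

 Second, we confine the geodesics. Put
 \[ u_j(x,y):=\Xi_j+\log\Big(L+\frac{|x|+|y|}{w}\Big)\geq1. \]
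 Then $|U_{I_j}(x,y)|\leq C_0\sigma u_j(x,y)$. Let $z$ be a geodesic on $I_j$ from $x$ to $y$, and let
 $\Delta w$ be its largest distance from its chord. It stays in the ball of radius $|x|+|y|+\Delta w$.
 Consider a dyadic subinterval of length $2^{-k}n\geq2$. By Lemma~\ref{lem:basic}(iii), the position of
 $z$ at the middle time differs from the average of its positions at the two ends by at most
 \[ C2^{-k/2}w\big(u_j(x,y)+k+\log(1+\Delta)\big)^{1/2}. \]
 Summing over $k$ yields $\Delta\leq C(u_j(x,y)+\log(1+\Delta))^{1/2}$, and thus
 $\Delta^2\leq Cu_j(x,y)$. We can therefore fix $C_1\geq1$, depending only on $d$, such that
 \begin{equation} \label{eq:confine}
  |U_{I_j}(x,y)|\leq C_1\sigma u_j(x,y)\quad\text{and}\quad4\Delta^2\leq C_1u_j(x,y).
 \end{equation}

 Third, we define new weights. Let $b:=6C_1\log L$ and $\kappa:=\sqrt b\,w$, so that
 $\kappa^2/n=b\sigma$ and $\kappa\geq2$. Define $U^{\rm loc}_j$ like $U_{I_j}$, with the same constant
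 $m_n$, but maximize only over the paths that stay within distance $\kappa/2$ of their chord. Let
 $\hat\eta_j(x,y)$ be the projection of $U^{\rm loc}_j(\kappa x,\kappa y)/(b\sigma)$ onto $[-1,1]$. As
 in Lemma~\ref{lem:basic}(i), these fields are continuous and stationary. If $(x,y)$ lies over $E$, then
 $\hat\eta_j(x,y)$ uses the old weights only at pairs lying over $\kappa E+[-\kappa/2,\kappa/2]$. Hence
 $(\hat\eta_j)_{j\in\N}$ satisfies Assumption~\ref{ass:medium}. We mark the associated quantities with a
 hat.

 By inequality~\eqref{eq:confine}, the difference
 $U_{I_j}(x,y)-b\sigma\hat\eta_j(x/\kappa,y/\kappa)$ vanishes if $u_j(x,y)\leq6\log L$. Otherwise, its
 absolute value is at most $2C_1\sigma u_j(x,y)$. If $|x|,|y|\leq L^2w$, then
 $u_j(x,y)\leq\Xi_j+3\log L$, so $u_j(x,y)>6\log L$ implies $u_j(x,y)\leq2\Xi_j$. We conclude that
 \begin{equation} \label{eq:trunc}
  \big|U_{I_j}(x,y)-b\sigma\hat\eta_j(x/\kappa,y/\kappa)\big|\leq4C_1\sigma\Xi_j
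  \quad\text{for all } |x|,|y|\leq L^2w.
 \end{equation}

 Fourth, we compare the two semigroups. Let $|x|,|y|\leq Lw$. For a path $z$ on $[0,L]$ from $x$ to
 $y$, put
 \begin{align*}
  \Psi(z)&:=\sum_{j=1}^LU_{I_j}(z_{j-1},z_j)-\frac{\cK(z)}{n},\\
  \hat\Psi(z)&:=b\sigma\sum_{j=1}^L\hat\eta_j(z_{j-1}/\kappa,z_j/\kappa)-\frac{\cK(z)}{n}.
 \end{align*}
 The semigroup property and equation~\eqref{eq:reduced} give
 \begin{align*}
  \sup\Psi&=U_{[0,nL]}(x,y)+m_{nL}-Lm_n,\\
  \sup\hat\Psi&=b\sigma\big(\hat U_{[0,L]}(x/\kappa,y/\kappa)+\hat m_L\big)\geq-b\sigma L.
 \end{align*}
 Write $\max_j|z_j|=Rw$. If $R\leq L^2$, then $|\Psi(z)-\hat\Psi(z)|\leq4C_1\sigma\Xi$ by
 inequality~\eqref{eq:trunc}. If $R>L^2$, then $\cK(z)/n\geq\sigma R^2/(8L)$ by
 equation~\eqref{eq:reduced}. For large $L$, this implies $\hat\Psi(z)<-b\sigma L$ and
 \[ \Psi(z)\leq C_1\sigma\big(\Xi+L\log(3R)\big)-\frac{\sigma R^2}{8L}\leq C_1\sigma\Xi-b\sigma L. \]
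 Altogether, $|\sup\Psi-\sup\hat\Psi|\leq4C_1\sigma\Xi$.

 Finally, we apply Theorem~\ref{thm:log} and Lemma~\ref{lem:basic}(ii) to the new weights. With the
 constant $c:=b\sigma\hat m_L+Lm_n-m_{nL}$, we obtain
 \[ \Big\|\sup_{|x|,|y|\leq Lw}\big|U_{[0,nL]}(x,y)-c\big|\Big\|_\Phi
    \leq4C_1\sigma+b\sigma\|\hat U^*_{[0,L]}(L)\|_\Phi\leq\frac{C\sigma\sqrt L}{\log L}. \]
 Since $U_{[0,nL]}$ is centered, $\|c\|_\Phi$ obeys the same bound by Lemma~\ref{lem:orlicz}(i).
 Moreover, $w_{nL}\leq Lw$. If $L$ is large enough, depending only on $d$, it follows that
 $\|U^*_{[0,nL]}(w_{nL})\|_\Phi\leq\sigma\sqrt L/2=\sigma_{nL}$.
\end{proof}

\section{The KPZ equation}
\label{sec:KPZ}

We return to equation~\eqref{eq:KPZ}. From now on, the constants $C,c>0$ may depend on $d$, $a$ and
$\varphi$.

\begin{assumption} \label{ass:KPZ}
 The matrix $a\in\R^{d\times d}$ is symmetric and positive semidefinite, $\xi$ is a white noise on
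 $\R\times\R^d$, and $\varphi\in C_c^\infty(\R^d)$.
\end{assumption}

We put $\nu:=1+|a|$, where $|a|$ is the operator norm, and
\[ B(t,x):=\int_0^t\int_{\R^d}\varphi(x-y)\,\xi(\dd r,\dd y). \]
Almost surely, $B$ and its spatial derivatives are continuous and grow at most logarithmically in $x$,
locally uniformly in $t$. By Fernique's theorem and Brownian scaling, the random variable
\[ \zeta_t:=1+\sup\big\{(1+|x|)^{-1/4}|D^kB(r,x)|\colon r\in[0,t],\ x\in\R^d,\ 0\leq k\leq3\big\} \]
satisfies
\begin{equation} \label{eq:zeta}
 \P\big(\zeta_t>u\sqrt t\big)\leq Ce^{-cu^2}\quad\text{for all } t,u\geq1.
\end{equation}

\subsection{Domination of the solution operators}

As in~\cite[Section~2]{BaKh}, we define the solution by the stochastic control formula. Fix a
realization of $B$, times $0\leq s<t$ and $x\in\R^d$. A \emph{controlled path} is a process
\[ X_r=x+\int_s^r\alpha_u\,\dd u+\sqrt a\,(W_r-W_s),\qquad r\in[s,t], \]
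on an arbitrary auxiliary filtered probability space. Here $W$ is a Brownian motion, and $\alpha$ is
progressively measurable with $e(X):=E\int_s^t|\alpha_r|^2\,\dd r<\infty$. The letters $P$ and $E$ refer
to the auxiliary space, while $\P$ and $\E$ refer to the noise. The noise collected by $X$ is
\[ \Gamma(B,X):=E\Big[B(t,X_t)-B(s,x)
   -\int_s^t\Big(\alpha_r\cdot\nabla B+\tfrac12\tr(aD^2B)\Big)(r,X_r)\,\dd r\Big]. \]
If $B$ is smooth in time, It\^o's formula shows that this equals $E\int_s^t\partial_rB(r,X_r)\,\dd r$.
By approximation, we obtain three facts for our $B$.
\begin{enumerate}
 \item $\Gamma(B,X)$ depends only on the increments of $B$ on $[s,t]$.
 \item Replacing $\xi$ by $\xi+g$ with $g\in L^2$ adds $\langle g,\varrho_X\rangle$ to $\Gamma(B,X)$,
  where $\varrho_X(r,y):=\one_{[s,t]}(r)E[\varphi(X_r-y)]$. We have
  $\|\varrho_X\|_{L^2}^2\leq(t-s)\|\varphi\|_{L^2}^2$.
 \item For a deterministic Lipschitz path $v$, we have $\Gamma(B,X+v)=\Gamma(B^v,X)$, where
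  \[ B^v(r,y):=B(r,y+v_r)-\int_0^r\dot v_u\cdot\nabla B(u,y+v_u)\,\dd u. \]
  The field $B^v$ belongs to the white noise $\xi^v(r,y):=\xi(r,y+v_r)$, so it has the same law as $B$.
\end{enumerate}
Moreover, for $t\geq1$, the bound $E[\sup_r|X_r|^2]\leq Ct(1+|x|^2+e(X))$ and H\"older's inequality give
\begin{equation} \label{eq:crude}
 |\Gamma(B,X)|\leq C\zeta_tt^2\big(1+|x|^2+e(X)\big)^{5/8}.
\end{equation}

Let $\psi$ be a Borel functional of the path with values in $(-\infty,\infty]$, whose negative part
grows at most quadratically. We define
\[ \cE_{s,t,x}(\psi):=\sup_X\Big(\Gamma(B,X)-\tfrac12e(X)+E[\psi(X)]\Big),\qquad
   (S_{s,t}f)(x):=\cE_{s,t,x}\big(f(X_t)\big). \]
These maps are convex and monotone, and they commute with the addition of constants. By
inequality~\eqref{eq:crude} and its analogue for translated paths, $S_{s,t}0$ is finite, continuous and
of subquadratic growth. The dynamic programming principle~\cite{FS,HL} gives
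$S_{r,t}0=S_{r,s}S_{s,t}0$ for $r<s<t$.

The solution $h(t,x)$ of equation~\eqref{eq:KPZ} is $(S_{0,t}0)(x)$, computed for the time-reversed
noise $\xi(t-\cdot,\cdot)$. In particular, it has the same law as $(S_{0,t}0)(0)$. For $a=0$, this is
the Lax--Oleinik formula. If $a$ is a positive multiple of the identity, it is the Hopf--Cole solution,
and the law of the optimal controlled path is the directed polymer measure.

We call $X$ \emph{$\beta$-optimal for} $\psi$ if it attains $\cE_{s,t,x}(\psi)$ up to an error $\beta$.
In this case, every other functional $\Psi$ satisfies the subgradient inequality
\begin{equation} \label{eq:subgrad}
 E[\Psi(X)-\psi(X)]\leq\cE_{s,t,x}(\Psi)-\cE_{s,t,x}(\psi)+\beta.
\end{equation}
Upper bounds for the convex map $\cE_{s,t,x}$ thus control the optimal paths. They are provided by the
following counterpart of the domination in~\cite{BK}.

\begin{lemma} \label{lem:dom}
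 Let $(\psi_i)$ be a finite or countable family of real-valued Borel functionals, each of at most
 quadratic growth. Then $\cE:=\cE_{s,t,x}$ satisfies
 \[ \cE\Big(\nu\log\sum_ie^{\psi_i/\nu}\Big)\leq\nu\log\sum_ie^{\cE(\psi_i)/\nu}. \]
\end{lemma}
\begin{proof}
 By monotone convergence, we may assume that the family is finite. Let $X$ be a controlled path with
 drift $\alpha$, and define
 \[ \Psi:=\nu\log\sum_ie^{\psi_i(X)/\nu},\qquad q_i:=e^{(\psi_i(X)-\Psi)/\nu},\qquad p_i:=E[q_i]. \]
 Then $\sum_iq_i=1$. Let $P_i$ be the measure with density $q_i/p_i$, with expectation $E_i$ and
 relative entropy $H_i:=E_i[\log(q_i/p_i)]<\infty$.

 Let $q_i(r)$ be the martingale closed by $q_i$, and write its covariation with $W$ as
 $\int q_i(r)\theta^i_r\,\dd r$. By Girsanov's theorem, $W-\int\theta^i_r\,\dd r$ is a Brownian motion
 under $P_i$, and $\frac12E_i\int_s^t|\theta^i_r|^2\,\dd r\leq H_i$, see~\cite{Leo}. Thus $X$ is a
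 controlled path under $P_i$, with drift $\alpha+\sqrt a\,\theta^i$.

 From $\sum_iq_i(r)=1$, we get $\sum_iq_i(r)\theta^i_r=0$. When we average the rewards under the
 measures $P_i$ with the weights $p_i$, all terms that are linear in $\theta^i$ therefore cancel. As
 $|\sqrt a\,\theta|^2\leq\nu|\theta|^2$, we obtain
 \[ \sum_ip_i\cE(\psi_i)\geq\Gamma(B,X)-\tfrac12e(X)-\nu\sum_ip_iH_i+\sum_iE[q_i\psi_i(X)]. \]
 Since $\psi_i(X)=\Psi+\nu\log q_i$, the last sum equals $E[\Psi]+\nu\sum_ip_i(H_i+\log p_i)$. By
 Jensen's inequality,
 \[ \Gamma(B,X)-\tfrac12e(X)+E[\Psi]\leq\sum_ip_i\big(\cE(\psi_i)-\nu\log p_i\big)
    \leq\nu\log\sum_ie^{\cE(\psi_i)/\nu}. \qedhere \]
\end{proof}

\subsection{Reduction to a max-plus semigroup}

Let $\delta:=\eps_0/16$, with $\eps_0$ from Theorem~\ref{thm:power}. For a sufficiently large time step
$\tau$, we put
\[ \mu:=\tau^{-30},\qquad\tau':=\tau+\mu,\qquad K:=\tau^{1/2+\delta},\qquad\kappa:=(\tau'K)^{1/2}. \]
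Let $S_j:=S_{(j-1)\tau,j\tau}$ and $f_y(z):=-|z-y|^2/(2\mu)$. We define the kernels
\[ k_j(x,y):=(S_jf_y)(x),\qquad F_j(x,y):=k_j(x,y)+\frac{|x-y|^2}{2\tau'}-\bar k, \]
where $\bar k:=\E[k_1(0,0)]$. They are independent and identically distributed in $j$. We regard
$F:=F_1(0,0)$ as a function of $\xi$. By Lemma~\ref{lem:gauss}(i),
\begin{equation} \label{eq:F tail}
 \P(|F|>uK)\leq2\exp\big(-cu^2\tau^{2\delta}\big)\quad\text{for all } u\geq0.
\end{equation}

\begin{lemma} \label{lem:kernel}
 For all sufficiently large $\tau$, the following statements hold.
 \begin{enumerate}
  \item $F_1(x,y)=F(\xi^{v(x,y)})$, where $v(x,y)$ is the affine path $r\mapsto x+r(y-x)/\tau'$. In
   particular, $F_1$ is stationary on $\R^{2d}$.
  \item $F_1$ is Lipschitz continuous on $[0,1]^{2d}$ with constant at most $C\zeta_\tau^3\tau^6$.
  \item Let $F^{\rm loc}$ be the conditional expectation of $F$ given the restriction of $\xi$ to the
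   tube $O:=[0,\tau]\times\{|y|<\kappa/2\}$. Then $\|F-F^{\rm loc}\|_2\leq\exp(-c\tau^{2\delta})$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 First, write a controlled path starting at $x$ as $X+v$ with $v:=v(x,y)$ and $X_0=0$. With
 $p:=(y-x)/\tau'$, we have $v_\tau-y=-\mu p$, and hence
 \begin{align*}
  \tfrac12e(X+v)&=\tfrac12e(X)+p\cdot E[X_\tau]+\tfrac12\tau|p|^2,\\
  E[f_y(X_\tau+v_\tau)]&=E[f_0(X_\tau)]+p\cdot E[X_\tau]-\tfrac12\mu|p|^2.
 \end{align*}
 The linear terms cancel, and we find that
 \begin{equation} \label{eq:F rep}
  F_1(x,y)+\bar k=\sup_X\Big(\Gamma(B,X+v(x,y))-\tfrac12e(X)+E[f_0(X_\tau)]\Big).
 \end{equation}
 This proves~(i), since $(x,y)\mapsto v(x,y)$ is linear.

 Second, let $(x,y)\in[0,1]^{2d}$. As in inequality~\eqref{eq:crude}, both $\Gamma(B,X+v(x,y))$ and its
 gradient in $(x,y)$ are bounded by $C\zeta_\tau\tau^2(1+e(X))^{5/8}$. The feedback control
 $\alpha_r=-X_r/(\tau'-r)$ satisfies
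 \[ \tfrac12e(X)-E[f_0(X_\tau)]=\tfrac12\tr(a)\log(\tau'/\mu)\leq\tau. \]
 By comparison with this control and since $f_0\leq0$, the supremum in equation~\eqref{eq:F rep} can be
 restricted to the paths with $1+e(X)\leq C(\zeta_\tau\tau^2)^{8/3}$. This gives~(ii).

 Third, we estimate how far almost optimal paths wander. Write $\cE:=\cE_{0,\tau,0}$ and
 $\psi_0:=f_0(X_\tau)$. Fix $r\in[0,\tau]$ and $\lambda\in\R^d$, and let
 $v_u:=\lambda(u\wedge r-ur/\tau')$. If we substitute $X+v$ for $X$, the linear terms cancel as in the
 first step, and we get
 \begin{equation} \label{eq:tilt}
  \cE(\psi_0+\lambda\cdot X_r)=\bar k+F(\xi^v)+\tfrac12|\lambda|^2r(1-r/\tau').
 \end{equation}
 Let $\theta:=1/(4\sqrt d)$, let $\lambda_1,\dots,\lambda_{2d}$ be the vectors
 $\pm\theta\kappa e_l/\tau'$ with $1\leq l\leq d$, and put
 \[ \psi_i:=\psi_0+\lambda_i\cdot X_r-\theta^2K,\qquad\Psi:=\nu\log\sum_{i=0}^{2d}e^{\psi_i/\nu}. \]
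 We always have $\Psi\geq\psi_0$. If $|X_r|>\kappa/4$, then $\psi_i\geq\psi_0$ for some $i\geq1$, and
 hence $\Psi\geq\psi_0+\nu\log2$. Let $v^i$ be the path in equation~\eqref{eq:tilt} that belongs to
 $\lambda_i$. By inequality~\eqref{eq:subgrad} and Lemma~\ref{lem:dom}, every $\beta$-optimal path for
 $\psi_0$ satisfies
 \[ P(|X_r|>\kappa/4)\leq2\beta+R_r,\quad\text{where}\quad
    R_r:=1\wedge2\sum_{i=1}^{2d}\exp\left(\frac{F(\xi^{v^i})-F-\theta^2K/2}{\nu}\right). \]
 Inequality~\eqref{eq:F tail} gives $\E R_r\leq\exp(-c\tau^{2\delta})$, uniformly in $r$.

 Finally, let $X^n$ be $1/n$-optimal for $\psi_0$, and let $\varrho$ be a weak limit point of
 $(\varrho_{X^n})_{n\in\N}$ in $L^2$. Then $F(\xi+g)\geq F(\xi)+\langle\varrho,g\rangle$ for all
 $g\in L^2$, so $\varrho=DF$ almost surely. For large $\tau$, the support of $\varphi$ lies in the open
 ball of radius $\kappa/4$. Jensen's inequality gives
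 \[ \|\one_{O^c}DF\|_{L^2}^2\leq\liminf_{n\to\infty}\|\varphi\|_{L^2}^2\int_0^\tau
    P(|X^n_r|>\kappa/4)\,\dd r\leq\|\varphi\|_{L^2}^2\int_0^\tau R_r\,\dd r. \]
 Part~(iii) now follows from Lemma~\ref{lem:gauss}(ii).
\end{proof}

We can now define the weights. Choose a Borel version of $F^{\rm loc}$ that depends only on $\xi|_O$,
and let $\Pi$ be the projection of $\R$ onto $[-1,1]$. Let $\eta_1(x,y)$ be the average of
\[ \Pi\big(F^{\rm loc}(\xi^{v(x',y')})/K\big) \]
over all $(x',y')$ in the ball of radius $\mu$ around $(\kappa x,\kappa y)$. Define $\eta_j$ in the same
way from the noise on $[(j-1)\tau,j\tau]$. These fields are independent, identically distributed,
continuous and stationary. If $(x,y)$ lies over $E$, then $\eta_j(x,y)$ depends only on the noise at
points whose first spatial coordinate belongs to $\kappa E+(-\kappa,\kappa)$. Hence
Assumption~\ref{ass:medium} is satisfied. In the rest of the paper, $A_I$, $\cL_I$, $U_I$ and $m_n$
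refer to these weights.

\begin{theorem} \label{thm:red}
 Let $\tau$ be sufficiently large, let $L\leq5\tau^{1/4}$ be a positive integer, and set
 $G_L:=\max_y\cL_{[0,L]}(0,y)$. With probability at least $1-\exp(-\tau^\delta)$,
 \[ \big|(S_{0,L\tau}0)(0)-L\bar k-KG_L\big|\leq CL\log\tau. \]
\end{theorem}
\begin{proof}
 First, we show that the following bounds hold with the stated probability for all $j\leq L$ and
 $x,y\in\R^d$, where $R:=|x|+|y|$.
 \begin{enumerate}[label=(\alph*)]
  \item The local Lipschitz constant of $F_j$ at $(x,y)$ is at most $\tau^{10}(1+R)$.
  \item $|F_j(x,y)|\leq K\max\{1,R\tau^{-4}\}$.
  \item $|F_j(x,y)-K\eta_j(x/\kappa,y/\kappa)|\leq1$ if $R\leq2\tau^3$.
 \end{enumerate}
 By Lemma~\ref{lem:kernel}(i),~(ii) and inequality~\eqref{eq:zeta}, the Lipschitz constant of $F_j$ on
 the unit cube at $q\in\Z^{2d}$ exceeds $C\tau^9(1+|q|)$ with probability at most
 $C\exp(-c\tau(1+|q|)^{2/3})$. A union bound gives~(a). By inequality~\eqref{eq:F tail}, the bound~(b)
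 holds with $K/2$ in place of $K$ on the lattice $\mu\Z^{2d}$, except on an event of probability at most
 $\tau^C\exp(-c\tau^{2\delta})$. It extends to all points by~(a). By Lemma~\ref{lem:kernel}(iii) and
 Markov's inequality, except on another event of such a probability, the integral of
 $|F-F^{\rm loc}|(\xi^{v(x,y)})$ over $\{R\leq3\tau^3\}$ is less than half the volume of a ball of
 radius $\mu$ in $\R^{2d}$. The same holds for the other time steps. Since $\Pi$ is a contraction, (c)
 now follows from~(a) and~(b).

 From now on, assume (a)--(c). As $\kappa^2/\tau'=K$, every path $z$ on $[0,L]$ with
 $\max_j|z_j|\leq\tau^3$ satisfies
 \begin{equation} \label{eq:near}
  \Big|\sum_{j=1}^Lk_j(z_{j-1},z_j)-L\bar k-KA_{[0,L]}(z/\kappa)\Big|\leq L.
 \end{equation}

 Second, we prove the lower bound. Choose $z$ with $z_0=0$ such that $z/\kappa$ attains $G_L$.
 Comparison with the zero path shows that $|z_j|\leq2L\kappa\leq\tau^3$. By~(a) and the choice of $\mu$,
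 we have for all $x\in\R^d$ and $1\leq j<L$,
 \[ k_{j+1}(x,z_{j+1})-k_{j+1}(z_j,z_{j+1})\geq-C\tau^{10}\big(\tau^3+|x-z_j|\big)|x-z_j|
    \geq f_{z_j}(x)-1. \]
 In other words, $S_{j+1}f_{z_{j+1}}\geq f_{z_j}+k_{j+1}(z_j,z_{j+1})-1$. Starting from
 $0\geq f_{z_L}$, monotonicity and inequality~\eqref{eq:near} give
 \[ (S_1\cdots S_L0)(0)\geq\sum_{j=1}^Lk_j(z_{j-1},z_j)-L\geq L\bar k+KG_L-2L. \]

 Third, we prove the upper bound. For a continuous function $g$ and $y\in\mu\Z^d$, let $g^*(y)$ be the
 maximum of $g$ on $y+[0,\mu]^d$. Since $f_y\geq-1$ on this cube, we have
 \[ g\leq1+\nu\log\sum_{y\in\mu\Z^d}e^{(f_y+g^*(y))/\nu}. \]
 Lemma~\ref{lem:dom} therefore dominates $S_j$ by a certainty equivalent:
 \[ (S_jg)(x)\leq1+\nu\log\sum_{y\in\mu\Z^d}e^{(k_j(x,y)+g^*(y))/\nu}. \]
 By~(a), the maximum of $k_j(\cdot,y)$ on $x+[0,\mu]^d$ is at most
 $k_j(x,y)+\tau^{-10}(1+|x|+|y|)$. Iterating the previous inequality, we obtain
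 \begin{equation} \label{eq:sum}
  (S_1\cdots S_L0)(0)\leq L\bar k+L+\nu\log\sum_ze^{\Lambda(z)/\nu}.
 \end{equation}
 Here the sum runs over all paths in $\mu\Z^d$ with $z_0=0$, and
 \[ \Lambda(z):=\sum_{j=1}^Lk_j(z_{j-1},z_j)-L\bar k+L\tau^{-10}(1+2\|z\|),\qquad
    \|z\|:=\max_j|z_j|. \]
 There are at most $\tau^{CL}$ paths with $\|z\|\leq\tau^3$, and they satisfy
 $\Lambda(z)\leq KG_L+2L$ by inequality~\eqref{eq:near}. If $\|z\|>\tau^3$, then~(b) gives
 \[ \Lambda(z)\leq\|z\|-\frac{\|z\|^2}{2L\tau'}\leq-\tau\|z\|. \]
 At most $(Ci/\mu)^{dL}$ paths satisfy $\|z\|\leq i$. Hence the paths with $\|z\|>\tau^3$ contribute at
 most $e^{-\tau^2}$ to the sum in inequality~\eqref{eq:sum}. This is less than $e^{KG_L/\nu}$, because
 $KG_L\geq-KL\geq-\tau$. The upper bound follows.
\end{proof}

\subsection{The fluctuation and wandering exponents}

We now prove the main result.

\begin{theorem} \label{thm:main}
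 For every $d\geq1$, there is $\eps>0$ with the following property. Under Assumption~\ref{ass:KPZ},
 there are $\gamma,C\geq0$ such that the solution of equation~\eqref{eq:KPZ} satisfies
 \[ \|h(t,x)-\gamma t\|_\Phi\leq Ct^{1/2-\eps}\quad\text{for all } t\geq1 \text{ and } x\in\R^d. \]
 In particular, $\Var h(t,x)=O(t^{1-2\eps})$ and $|\E[h(t,x)]-\gamma t|=O(t^{1/2-\eps})$.
\end{theorem}
\begin{proof}
 Let $\eps:=\delta/4$. It suffices to consider $h_t:=(S_{0,t}0)(0)$.

 First, let $\tau$ be large, let $L\in[\tau^{1/4},5\tau^{1/4}]$ be a power of two, and put $t:=L\tau$.
 The maximum defining $G_L$ is attained at a point $y$ with $|y|\leq2L$, and a geodesic from $0$ to $0$
 on $[0,2L]$ stays in the ball of radius $4L$. Hence
 \[ |G_L-m_L|\leq U^*_{[0,L]}(4L)\quad\text{and}\quad|m_{2L}-2m_L|\leq2\,\E\big[U^*_{[0,L]}(4L)\big]. \]
 Theorem~\ref{thm:power} and Lemma~\ref{lem:basic}(ii) give
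 \begin{equation} \label{eq:gain}
  K\|U^*_{[0,L]}(4L)\|_\Phi\leq C\tau^{1/2+\delta}L^{1/2-16\delta}\log L
  \leq Ct^{1/2}\tau^{-3\delta}\log\tau.
 \end{equation}
 By Theorem~\ref{thm:red} and Lemma~\ref{lem:orlicz}(i), the variable $Z:=h_t-L\bar k-Km_L$ therefore
 satisfies
 \begin{equation} \label{eq:Z tail}
  \P\big(|Z|>t^{1/2}\tau^{-\delta}\big)\leq2\exp(-\tau^\delta).
 \end{equation}

 Second, we pass to the Orlicz norm. Lemma~\ref{lem:gauss}(i) gives
 $\E[e^{\lambda(Z-\E Z)}]\leq e^{C\lambda^2t}$ for all $\lambda\in\R$. Together with
 inequality~\eqref{eq:Z tail}, this forces $|\E Z|\leq Ct^{1/2}$. For
 $\lambda:=t^{-1/2}\tau^{\delta/3}$, we get $\E[e^{2\lambda|Z|}]\leq\exp(C\tau^{2\delta/3})$. By
 inequality~\eqref{eq:Z tail} and the Cauchy--Schwarz inequality,
 \[ \E\big[e^{\lambda|Z|}\big]\leq\exp\big(\tau^{-2\delta/3}\big)
    +2\exp\big(C\tau^{2\delta/3}-\tau^\delta/2\big)\leq2. \]
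 Since $t\leq5\tau^{5/4}$, we conclude for large $\tau$ that
 \begin{equation} \label{eq:Z norm}
  \|h_t-L\bar k-Km_L\|_\Phi\leq t^{1/2}\tau^{-\delta/3}\leq t^{1/2-\eps}.
 \end{equation}

 Third, let $t$ be any large time. Let $L$ be the smallest power of two with $L^5\geq t$, and put
 $\tau:=t/L$. Both $L$ and $2L$ belong to $[\tau^{1/4},5\tau^{1/4}]$. We apply
 inequality~\eqref{eq:Z norm} to both, with the same $\tau$ and hence the same weights. In view of
 inequality~\eqref{eq:gain}, we obtain
 \begin{equation} \label{eq:doubling}
  \|h_t-\E h_t\|_\Phi\leq2t^{1/2-\eps}\quad\text{and}\quad|\E h_{2t}-2\E h_t|\leq Ct^{1/2-\eps}.
 \end{equation}

 Finally, we identify the mean. The choice $\alpha=0$ shows that $\E h_t\geq0$. The operator $S_{0,s}$
 is convex and independent of the stationary field $S_{s,s+t}0$, so Jensen's inequality gives
 $\E h_{s+t}\geq\E h_s+\E h_t$. By Fekete's lemma, $\E h_t/t$ converges to its supremum
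 $\gamma\in[0,\infty]$. Summing the second bound in~\eqref{eq:doubling} over the times $2^it$ with the
 weights $2^{-i-1}$ shows that $\gamma<\infty$ and $|\E h_t-\gamma t|\leq Ct^{1/2-\eps}$. This proves
 the claim for large $t$. For bounded $t$, it follows from $0\leq\E h_t\leq\gamma t$ and
 Lemma~\ref{lem:gauss}(i).
\end{proof}

By monotonicity, Theorem~\ref{thm:main} remains true for every bounded continuous initial condition.
Our last result bounds the transversal fluctuations. It applies in particular to the directed polymer
measure if $a$ is a positive multiple of the identity, and to the optimal paths of the Lax--Oleinik
formula if $a=0$.

\begin{corollary} \label{cor:wander}
 For all $t\geq1$ and $r\in[0,t]$, there is a random variable $R$ with
 $\|R\|_\Phi\leq Ct^{3/4-\eps/2}$ such that $E|X_r|\leq R$ for every controlled path $X$ that is
 $1$-optimal for $\cE_{0,t,0}(0)$.
\end{corollary}
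\begin{proof}
 Write $\cE:=\cE_{0,t,0}$. Let $\theta:=t^{-1/4-\eps/2}$, and let $\lambda_1,\dots,\lambda_{2d}$ be the
 vectors $\pm\theta e_l$ with $1\leq l\leq d$. Since
 $\theta|X_r|/\sqrt d\leq\nu\log\sum_ie^{\lambda_i\cdot X_r/\nu}$, inequality~\eqref{eq:subgrad} and
 Lemma~\ref{lem:dom} imply
 \[ \frac{\theta}{\sqrt d}\,E|X_r|\leq1+\nu\log(2d)+\max_i\big(\cE(\lambda_i\cdot X_r)-\cE(0)\big). \]
 Substituting $X_u+\lambda_i(u\wedge r)$ for $X_u$ shows that $\cE(\lambda_i\cdot X_r)$ has the same law
 as $\cE(0)+\theta^2r/2$. By Theorem~\ref{thm:main}, the right-hand side has Luxemburg norm at most
 $C(t^{1/2-\eps}+\theta^2t)\leq Ct^{1/2-\eps}$. Dividing by $\theta/\sqrt d$ gives the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ}
K.~S. Alexander and N.~Zygouras.
\newblock Subgaussian concentration and rates of convergence in directed polymers.
\newblock {\em Electron. J. Probab.}, 18, no.~5, 2013.

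\bibitem{BCK}
Y.~Bakhtin, E.~Cator, and K.~Khanin.
\newblock Space-time stationary solutions for the {B}urgers equation.
\newblock {\em J. Amer. Math. Soc.}, 27:193--238, 2014.

\bibitem{BaKh}
Y.~Bakhtin and K.~Khanin.
\newblock On global solutions of the random {H}amilton--{J}acobi equations and the {KPZ} problem.
\newblock {\em Nonlinearity}, 31:R93--R121, 2018.

\bibitem{BQS}
M.~Bal\'azs, J.~Quastel, and T.~Sepp\"al\"ainen.
\newblock Fluctuation exponent of the {KPZ}/stochastic {B}urgers equation.
\newblock {\em J. Amer. Math. Soc.}, 24:683--708, 2011.

\bibitem{BSS1}
R.~Basu, V.~Sidoravicius, and A.~Sly.
\newblock Rotationally invariant first passage percolation: concentration and scaling relations.
\newblock {\em Preprint}, 2023.

\bibitem{BSS2}
R.~Basu, V.~Sidoravicius, and A.~Sly.
\newblock Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier.
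\newblock {\em Preprint}.

\bibitem{BKS}
I.~Benjamini, G.~Kalai, and O.~Schramm.
\newblock First passage percolation has sublinear distance variance.
\newblock {\em Ann. Probab.}, 31:1970--1978, 2003.

\bibitem{BK}
J.~Blessing and M.~Kupper.
\newblock Viscous {H}amilton--{J}acobi equations in exponential {O}rlicz hearts.
\newblock {\em J. Math. Pures Appl.}, 163:654--672, 2022.

\bibitem{Bog}
V.~I. Bogachev.
\newblock {\em Gaussian measures}.
\newblock American Mathematical Society, Providence, 1998.

\bibitem{BLM}
S.~Boucheron, G.~Lugosi, and P.~Massart.
\newblock {\em Concentration inequalities}.
\newblock Oxford University Press, Oxford, 2013.

\bibitem{Cha14}
S.~Chatterjee.
\newblock {\em Superconcentration and related topics}.
\newblock Springer, Cham, 2014.

\bibitem{Cha23}
S.~Chatterjee.
\newblock Superconcentration in surface growth.
\newblock {\em Random Structures Algorithms}, 62:304--334, 2023.

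\bibitem{DGRZ}
A.~Dunlap, Y.~Gu, L.~Ryzhik, and O.~Zeitouni.
\newblock Fluctuations of the solutions to the {KPZ} equation in dimensions three and higher.
\newblock {\em Probab. Theory Related Fields}, 176:1217--1258, 2020.

\bibitem{ES}
B.~Efron and C.~Stein.
\newblock The jackknife estimate of variance.
\newblock {\em Ann. Statist.}, 9:586--596, 1981.

\bibitem{FS}
W.~H. Fleming and H.~M. Soner.
\newblock {\em Controlled {M}arkov processes and viscosity solutions}.
\newblock Springer, New York, second edition, 2006.

\bibitem{Gra}
B.~T. Graham.
\newblock Sublinear variance for directed last-passage percolation.
\newblock {\em J. Theoret. Probab.}, 25:687--702, 2012.

\bibitem{HL}
U.~G. Haussmann and J.-P. Lepeltier.
\newblock On the existence of optimal controls.
\newblock {\em SIAM J. Control Optim.}, 28:851--902, 1990.

\bibitem{KPZ}
M.~Kardar, G.~Parisi, and Y.-C. Zhang.
\newblock Dynamic scaling of growing interfaces.
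\newblock {\em Phys. Rev. Lett.}, 56:889--892, 1986.

\bibitem{Kes}
H.~Kesten.
\newblock Aspects of first passage percolation.
\newblock In {\em \'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, volume 1180 of {\em Lecture
  Notes in Math.}, pages 125--264. Springer, Berlin, 1986.

\bibitem{Leo}
C.~L\'eonard.
\newblock Girsanov theory under a finite entropy condition.
\newblock In {\em S\'eminaire de Probabilit\'es XLIV}, volume 2046 of {\em Lecture Notes in Math.},
  pages 429--465. Springer, Heidelberg, 2012.

\bibitem{MU}
J.~Magnen and J.~Unterberger.
\newblock The scaling limit of the {KPZ} equation in space dimension 3 and higher.
\newblock {\em J. Stat. Phys.}, 171:543--598, 2018.

\bibitem{MN}
I.~Matic and J.~Nolen.
\newblock A sublinear variance bound for solutions of a random {H}amilton--{J}acobi equation.
\newblock {\em J. Stat. Phys.}, 149:342--361, 2012.

\bibitem{Mej}
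O.~Mejane.
\newblock Upper bound of a volume exponent for directed polymers in a random environment.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 40:299--308, 2004.

\bibitem{MSZ}
C.~Mukherjee, A.~Shamov, and O.~Zeitouni.
\newblock Weak and strong disorder for the stochastic heat equation and continuous directed polymers in
  $d\geq3$.
\newblock {\em Electron. Commun. Probab.}, 21, no.~61, 2016.

\bibitem{NP}
C.~M. Newman and M.~S.~T. Piza.
\newblock Divergence of shape fluctuations in two dimensions.
\newblock {\em Ann. Probab.}, 23:977--1005, 1995.

\bibitem{Pet}
V.~V. Petrov.
\newblock {\em Sums of independent random variables}.
\newblock Springer, New York, 1975.

\end{thebibliography}

\end{document}
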